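\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\begin{trivlist}\item[]{\bf #1.}}{\hfill$\square$\end{trivlist}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Kb}{{\overline K}}
\newcommand{\n}{{\mathbf n}}
\newcommand{\ddc}{{\rm dd^c}}
\newcommand{\dc}{{\rm d^c}}
\renewcommand{\d}{{\rm d}}
\newcommand{\dist}{{\rm dist}}

\title{Decay of correlations for cohomologically hyperbolic rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the equilibrium measure of a cohomologically hyperbolic rational map defined over a number field is exponentially mixing of all orders and satisfies the central limit theorem, in any dimension. The same is true for almost every member of an algebraic family of such maps defined over $\overline\Q$.
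\end{abstract}

\section{Introduction}

Let $f$ be a dominant rational self-map of a connected complex projective manifold $X\subset\P^a$ of dimension $k\geq1$. Denote by $\omega$ the Fubini-Study form in the class of a hyperplane and set
$$\deg_q(f^n):=\int_X (f^n)^*\omega^q\wedge\omega^{k-q},\qquad d_q:=\lim_{n\to\infty}\deg_q(f^n)^{1/n}.$$
The {\it dynamical degrees} $d_0,\dots,d_k$ exist and are birational invariants, and the topological entropy of $f$ is at most $\max\log d_q$ \cite{DS1}. The ratios $d_q/d_{q-1}$, which we call the {\it multipliers} of $f$, form a non-increasing sequence. The map is {\it cohomologically hyperbolic} if no multiplier is equal to 1. Equivalently, one degree $d_p$, with $p\geq1$, is strictly larger than the others.

Guedj \cite{Guedj} conjectured that such a map has a canonical invariant measure which gives no mass to hypersurfaces, is mixing and hyperbolic, is the unique measure of maximal entropy, and describes the periodic points. The natural candidate, that we call the {\it equilibrium measure}, is the limit of the probability measures
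$$\mu_n:=\frac{(f^n)^*\omega^p\wedge(f^n)_*\omega^{k-p}}{\deg_p(f^{2n})}.$$
The product is taken on a Zariski open set where both forms are smooth.

Dinh \cite{Dinh} proved that this measure is exponentially mixing for H\'enon maps and for a class of regular automorphisms of $\C^k$, and he raised the question for more general birational maps. Exponential mixing is also known for maps of large topological degree \cite{DS2}, for automorphisms with simple action on cohomology \cite{DS3}, and for generic maps in certain families of birational maps of $\P^k$ \cite{Vigny}. See \cite{BianchiDinh,DTV2} for mixing of all orders. Apart from the case $p=k$, these works rely on Green currents with well-controlled potentials, and so on strong hypotheses about the orbits of the indeterminacy sets. Our main result needs no such hypothesis, and no algebraic stability.

\begin{theorem}\label{main}
Let $f$ be cohomologically hyperbolic, and assume that $X$ and $f$ are defined over a number field. Then $\mu_n$ converges to an invariant probability measure $\mu$, which has no mass on proper analytic sets and has maximal entropy $\log d_p$. For all $s\geq2$ and $0<\alpha\leq2$, there are $c>0$ and $0<\theta<1$ such that
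\begin{equation}\label{mix}
\Big|\int\prod_{j=1}^s\varphi_j\circ f^{n_j}\,\d\mu-\int\prod_{j\leq i}\varphi_j\circ f^{n_j}\,\d\mu\int\prod_{j>i}\varphi_j\circ f^{n_j}\,\d\mu\Big|\leq c\,\theta^{n_{i+1}-n_i}\prod_{j=1}^s\|\varphi_j\|_{{\cal C}^\alpha}
\end{equation}
for all $0\leq n_1\leq\dots\leq n_s$, all $1\leq i<s$ and all ${\cal C}^\alpha$ functions $\varphi_j$ on $X$.
\end{theorem}

\begin{corollary}\label{clt}
If $\varphi$ is a real H\"older function with $\int\varphi\,\d\mu=0$, then $n^{-1/2}\sum_{j<n}\varphi\circ f^j$ converges in law, with respect to $\mu$, to the centered Gaussian, possibly degenerate, of variance $\int\varphi^2\d\mu+2\sum_{j\geq1}\int\varphi\,(\varphi\circ f^j)\,\d\mu$.
\end{corollary}

\begin{theorem}\label{family}
Consider an irreducible algebraic family of rational self-maps, defined over $\overline\Q$, whose generic member is cohomologically hyperbolic. Then the conclusions of Theorem \ref{main} and Corollary \ref{clt} hold for Lebesgue almost every complex parameter.
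\end{theorem}

For instance, Theorem \ref{main} applies to every dominant rational map of a surface with $d_1\neq d_2$, and to every polynomial automorphism of $\C^3$ with $d_1\neq d_2$, provided the coefficients are algebraic. For surface maps with $d_1>d_2$, mixing without a rate was obtained under energy conditions in \cite{BedfordDiller,DDG}. Jonsson and Reschke \cite{JR} verified such a condition for birational surface maps over number fields.

The main point of Theorem \ref{main} is the estimate (\ref{mix}). We prove the other assertions so that the measure is identified within this paper. For other work on measures of maximal entropy of meromorphic maps, see \cite{DTV1,LuoZhou}. We do not study the uniqueness of the measure of maximal entropy, our rate $\theta$ is not sharp, and we say nothing about the parameters excluded in Theorem \ref{family}.

As in \cite{Dinh}, we view mixing as the equidistribution of a graph in a product of copies of $X$. However, we do not use Green currents. In Section 2, we construct many long orbits of bounded height. In Section 3, we show that the graph of $(f^{n_1},\dots,f^{n_r})$ lies in no hypersurface of $X^r$, unless the degree is exponentially large in the smallest gap $n_{i+1}-n_i$. In Section 4, we prove an arithmetic equidistribution estimate which only requires Zariski density up to such a degree. The speed of mixing is deduced in Section 5, and the entropy is computed in Section 6.

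\section{Orbits of bounded height}

From now on, $X$ and $f$ are defined over a field $K$ which is a finite extension of $\Q(t_1,\dots,t_e)$, and $f$ is cohomologically hyperbolic. For Theorem \ref{main}, the reader may take $e=0$. The letters $C>0$ and $0<\theta<1$ denote constants which may change from line to line.

We choose an embedding $\sigma:\Kb\to\C$ at random. The numbers $\sigma(t_i)$ are independent and follow the Fubini-Study measure of $\P^1$, and the extensions to any finite extension of $\Q(t_1,\dots,t_e)$ are equally likely. All complex objects below depend on $\sigma$, and $\E$ denotes the expectation. We will prove the conclusions of Theorem \ref{main} and Corollary \ref{clt} for almost every $\sigma$. This gives Theorem \ref{family}. It also gives Theorem \ref{main}, because each embedding of a number field has positive probability.

For an irreducible element $P$ of $\Z[t_1,\dots,t_e]$, we have $\E\log|\sigma(P)|\geq0$. Put $\log|\cdot|_P:=-\E\log|\sigma(P)|\cdot{\rm ord}_P$. Extend these non-archimedean absolute values to finite extensions, with the usual weights $n_v$. We get the product formula $\E\log|\sigma(z)|+\sum n_v\log|z|_v=0$ and the height
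$$h(x):=\E\log\|\sigma(x)\|+\sum_v n_v\log\max_i|x_i|_v\geq0$$
on projective spaces over $\Kb$. It has the following standard properties, as for number fields, see \cite{Moriwaki}.
\begin{itemize}
\item[(H1)] Let $\pi_i$ be morphisms from a smooth projective variety to projective spaces. If a positive multiple of $\sum a_i\pi_i^*{\cal O}(1)$ has a non-zero section, then $\sum a_ih\circ\pi_i$ is bounded from below on a dense Zariski open set.
\item[(H2)] Let $Q$ be a polynomial over $K$, homogeneous of degree $\ell_j$ in the point $y_j$. If $Q(y_1,\dots,y_M)\neq0$, then
$$\E\log\frac{|Q(y_1,\dots,y_M)|}{\prod\|y_j\|^{\ell_j}}\geq-\sum\ell_jh(y_j)-C_Q.$$
One can take $C_Q=0$ if $Q$ has integer coefficients.
\end{itemize}

Let $\Lambda$ be a $k$-tuple of hyperplanes and $h(\Lambda)$ the sum of their heights. Denote by $A$ the intersection of the first $k-p$ hyperplanes and by $B$ the intersection of the other $p$. For general $\Lambda$, the set $F_n(\Lambda)$ of points $x\in X\cap A$ whose orbit is defined up to time $n$ and satisfies $f^n(x)\in B$ has $\deg_p(f^n)$ elements.

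\begin{proposition}\label{small}
There are $m\geq1$ and $C>0$ with the following property. If $n$ is a positive multiple of $m$ and $\Lambda$ lies in a dense Zariski open set depending on $n$, then
$$h(f^j(x))\leq C(1+h(\Lambda))\qquad\text{for }x\in F_n(\Lambda)\text{ and }0\leq j\leq n.$$
In particular, there is $h_0$ such that, for every $n$, the points $x\in X(\Kb)$ with $h(f^j(x))\leq h_0$ for $0\leq j\leq n$ are Zariski dense.
\end{proposition}

The orbits $(x_{-N},\dots,x_N)$, with $x_{i+1}=f(x_i)$, are parametrized by the points $x_{-N}$ of a Zariski open subset of $X$. Let $\Gamma_N$ be a smooth projective compactification of this set on which all the $x_i$ are morphisms. Write $\omega_i:=x_i^*\omega$ and $H_i:=x_i^*{\cal O}(1)$. We will use the probability measure
$$\nu_N:=\frac{\omega_{-N}^{k-p}\wedge\omega_N^p}{\deg_p(f^{2N})}$$
on $\Gamma_N$. The law of $x_0$ under $\nu_N$ is $\mu_N$.

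Recall Siu's criterion \cite[Th. 2.2.15]{Lazarsfeld}: if $L,L'$ are nef on a projective variety of dimension $l$ and $L^l>l\,L^{l-1}\cdot L'$, then $L-L'$ is big. Inequalities of the following type, and their use for heights, go back to Xie \cite{Xie} and Matsuzawa-Wang \cite{MW}.

\begin{lemma}\label{big}
For $0<\eta\leq1$, there is $\delta>1$ such that $H_{-N}+H_N-\delta^NH_i$ is big for all large $N$ and all $|i|\leq(1-\eta)N$.
\end{lemma}
\begin{proof}
We have $(H_{-N}+H_N)^k\geq\deg_p(f^{2N})$. If two positive closed currents on $X$ are smooth on a Zariski open set, the mass of their product on this set is at most a constant times the product of their masses \cite{DS1}. Apply this to $(f^{N+i})_*\omega^{k-q-1}$ and $(f^{N-i})^*\omega^q$. We get
$$H_{-N}^{k-q-1}\cdot H_i\cdot H_N^q\leq C\deg_{q+1}(f^{N+i})\deg_q(f^{N-i}).$$
One of $q$, $q+1$ differs from $p$, and $N\pm i\geq\eta N$. So the right-hand side is exponentially small compared with $\deg_p(f^{2N})$. We conclude by Siu's criterion.
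\end{proof}

\begin{proof}[Proof of Proposition \ref{small}]
Fix $m$ large. By Lemma \ref{big} and (H1), for general $x$,
\begin{equation}\label{h1}
4h(f^m(x))\leq h(x)+h(f^{2m}(x))+C.
\end{equation}

Consider the variety of pairs $(x,\Lambda)$ with $x\in X\cap A$. Its generic fiber over the space of $\Lambda$'s is irreducible of dimension $p$. On this fiber, with $x_0=x$, we have $H_m^p=\deg_p(f^m)$ and $H_m^{p-1}\cdot H_0=\deg_{p-1}(f^m)$. So $H_m-4H_0$ is big there. A section of a multiple of this class on the generic fiber extends after twisting by a sufficiently ample class of the base. By (H1), for general such pairs,
\begin{equation}\label{h2}
4h(x)\leq h(f^m(x))+C(1+h(\Lambda)).
\end{equation}
Now consider the pairs with $f^m(x)\in B$. If $p<k$, we compare $\deg_p(f^m)$ with $\deg_{p+1}(f^m)$ and see that $H_0-4H_m$ is big on the generic fiber. If $p=k$, the fiber is finite and every line bundle on it has a non-zero section. Hence, for general such pairs,
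\begin{equation}\label{h3}
4h(f^m(x))\leq h(x)+C(1+h(\Lambda)).
\end{equation}

The pairs $(x,\Lambda)$ with $x\in F_n(\Lambda)$ form an irreducible variety, generically finite over the space of $\Lambda$'s. It dominates $X$, the first variety above, and, through $f^{n-m}$, the second one. So for general $\Lambda$ and every $x\in F_n(\Lambda)$, we can apply (\ref{h2}) at the beginning of the orbit, (\ref{h3}) at its end, and (\ref{h1}) in between. The maximum $u$ of the numbers $h(f^{jm}(x))$, $0\leq jm\leq n$, then satisfies $4u\leq2u+C(1+h(\Lambda))$. For the remaining times, use that $h\circ f\leq Ch+C$ on a dense Zariski open set.

For the last assertion, take hyperplanes whose coefficients are roots of unity. These tuples are Zariski dense and have bounded height.
\end{proof}

Let $Q$ be a homogeneous polynomial over $K$ which does not vanish identically on $X$. Put $\psi_Q(x):=1+\log^+\big(\|x\|^{\deg Q}/|Q(x)|\big)$.

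\begin{corollary}\label{moment}
We have $\E\int\psi_Q(x_i)\,\d\nu_N\leq C$ for all multiples $N$ of $m$ and all $|i|\leq N$, with $C$ independent of $N$ and $i$.
\end{corollary}
\begin{proof}
Let $\Psi(\Lambda)$ be the mean of $\psi_Q\circ f^{N+i}$ on $F_{2N}(\Lambda)$. This function is positive, and continuous outside a proper algebraic set. By Crofton's formula, $\int\psi_Q(x_i)\,\d\nu_N$ is the mean of $\Psi$ for the Fubini-Study measure.

Take for the coefficients of $\Lambda$ sums $\zeta+\zeta'$ of two roots of unity, where all the roots have distinct prime orders tending to infinity. Then $h(\Lambda)$ is bounded. Given $\sigma|_K$, the images of these roots by $\sigma$ become independent and uniform on the circle. The limit law of the coefficients is absolutely continuous, with a density bounded below by a positive constant near 0. In particular, $\Lambda$ is eventually general, and the limit law of $\Lambda$ dominates a fixed multiple of the Fubini-Study measure. By Proposition \ref{small} and (H2), $\E\Psi(\Lambda)\leq C$. Fatou's lemma gives the result.
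\end{proof}

\section{Zariski density of the graphs}

This section is purely algebraic. A polynomial of degree $\leq D$ on $X^r$ is a multi-homogeneous polynomial of degree $\leq D$ in each factor. Degrees of subvarieties are computed in the Segre embedding.

\begin{proposition}\label{dense}
For every $r\geq1$ there is $C_r>0$ with the following property. Let $D\geq2$ and let $0\leq n_1<\dots<n_r$ satisfy $n_{i+1}-n_i\geq C_r\log D$. If a polynomial of degree $\leq D$ over $\Kb$ vanishes at $(f^{n_1}(x),\dots,f^{n_r}(x))$ for generic $x$, then it vanishes on $X^r$.
\end{proposition}

Let $\Omega$ be an algebraic closure of $\Kb(X)$ and $x_0\in X(\Omega)$ the generic point. Extend $f^*$ to an automorphism $\tau$ of $\Omega$. In this section, $x_j:=\tau^j(x_0)$ for $j\in\Z$, so that $x_{j+1}=f(x_j)$.

We call a field $F$ with $\Kb\subset F\subset\Omega$ {\it stable} if it is finitely generated over $\Kb$ and $\tau(F)\subset F$. Then $\tau(\overline F)=\overline F$. Such a field is the function field of a smooth projective variety, on which $\tau$ induces a dominant rational map $g_F$.

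We will use geometric heights. Let $E$ be an algebraically closed field and $E(y)$ a finitely generated extension of positive transcendence degree. A polarized normal model of $E(y)$ defines a height $\hbar$ on the projective spaces over $\overline{E(y)}$, given by intersection numbers. It vanishes exactly at the $E$-points. A map given by polynomials of degree $c$ over $E$ multiplies it by at most $c$. For varieties over $E$, property (H1) holds with the lower bound 0.

The height of a cycle is the height of its Chow form. It is non-negative and additive. A proper intersection with a hypersurface of degree $c$ defined over $E$ multiplies it by $c$. The height of a product $\prod Y_i$ is $\sum_i c_i\,\hbar(Y_i)\prod_{j\neq i}\deg Y_j$, where the $c_i\geq1$ are multinomial coefficients.

\begin{lemma}\label{quot}
Let $F\subset F'$ be stable fields with $\overline F\neq\overline{F'}$. Then $g_{F'}$ is cohomologically hyperbolic. If $F'=F(y)$ for a point $y$ of a projective space and $\hbar$ is a geometric height for $\overline F(y)/\overline F$, then
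$$\lim_{j\to\infty}\hbar(\tau^jy)^{1/j}\geq d_p/d_{p-1}.$$
\end{lemma}
\begin{proof}
We use the product formula of Dinh-Nguy\^en \cite{DinhNguyen}. If a dominant rational map $\pi$ semi-conjugates $g'$ to $g$, then $d_q(g')=\max_j d_j(g)\,d_{q-j}(g'|\pi)$. The relative degrees $d_j(g'|\pi)$ measure the growth along the generic fibers of $\pi$. They are at least 1 and form a log-concave sequence. Hence the list of multipliers of $g'$ is the union of the list of multipliers of $g$ and the list of relative multipliers.

The field $F'(x_0)$ is stable and finite over $\Kb(X)$, so its map has the same multipliers as $f$. Therefore the multipliers of $g_{F'}$, and the relative multipliers of $g_{F'}$ over $g_F$, are multipliers of $f$. This proves the first assertion. The limit in the lemma is the first relative degree. It is a multiplier of $f$ and is at least 1, so it is at least $d_p/d_{p-1}$.
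\end{proof}

Denote by $\Phi$ the map $f\times\dots\times f$ on any power of $X$. The next lemma says that an invariant family of subvarieties has only finitely many members through a generic point. The use of jets is due to Pillay-Ziegler \cite{PZ}, in their proof of the dichotomy of Chatzidakis-Hrushovski \cite{CH} for difference fields.

\begin{lemma}\label{jet}
Let $W\subset X^l$ be an irreducible subvariety over $\Omega$, and let $\zeta$ be a generic point of $W$ over $\Omega$. Assume that $\Phi$ is defined and \'etale at $\zeta$, and that $\Phi(W)=\tau(W)$. Then $W$ is defined over $E_1:=\overline{\Kb(\zeta)}$.
\end{lemma}
\begin{proof}
The field of definition $F$ of $W$ over $\Kb$ is stable, because $\tau(W)=\Phi(W)$. Write $F=\Kb(y)$, where $y$ is the generic point of a smooth projective model. Assume that $y$ is not an $E_1$-point. Let $\hbar$ be a geometric height for $E_1(y)/E_1$, so that $\hbar(y)>0$.

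Since $\Phi(\zeta)$ is a generic point of $\tau(W)$, we can extend $\tau$ to an automorphism of $\overline{\Omega(\zeta)}$ with $\tau(\zeta)=\Phi(\zeta)$. It preserves $E_1$. Let $\mathfrak m$ be the maximal ideal of $\zeta$ in $X^l$. The ideal of $W$ defines a subspace of ${\cal O}_\zeta/\mathfrak m^b$. Denote by $J_b$ its Pl\"ucker point in a basis defined over $\Kb(\zeta)$. An automorphism over $E_1$ which fixes all the $J_b$ fixes $W$. As $E_1(y)$ is finitely generated, we have $E_1(J)=E_1(y)$ for $J=J_b$ with $b$ large.

The map $\Phi$ is \'etale at $\zeta$ and sends the smooth germ $(W,\zeta)$ to the smooth germ $(\tau W,\tau\zeta)$. So $\tau(J)$ is the image of $J$ by a projective transformation defined over $E_1$. It follows that $\hbar(\tau^jJ)$ does not depend on $j\in\Z$. Now express $y$ by polynomials in $J$ with coefficients in $E_1$, and apply $\tau^j$. We see that $\hbar(\tau^jy)$ is bounded for $j\in\Z$.

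On the other hand, $(\tau^jy)$ is a generic orbit of $g_F$, which is cohomologically hyperbolic by Lemma \ref{quot}. Lemma \ref{big} applied to $g_F$ gives $\hbar(\tau^{-N}y)+\hbar(\tau^Ny)\geq\delta^N\hbar(y)$ for $N$ large. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dense}]
We prove a relative statement by induction on $r$. Let $F$ be stable and $E:=\overline F$. Let $Y_j$ be the locus of $x_j$ over $E$, that is, the smallest subvariety defined over $E$ which contains $x_j$. We have $Y_j=\tau^j(Y_0)$, so these varieties have the same dimension and degree. The statement is the following.

\smallskip
{\it If $D\geq\max(2,\deg Y_0)$ and $n_{i+1}-n_i\geq C_r\log D$, then every polynomial of degree $\leq D$ over $E$ vanishing at $\xi:=(x_{n_1},\dots,x_{n_r})$ vanishes on $\prod Y_{n_i}$.}
\smallskip

The proposition is the case $F=\Kb$, after increasing $C_r$. The case $r=1$ is the definition of $Y_{n_1}$. Let $r\geq2$ and assume that some polynomial contradicts the statement. Below, $c$ and $C$ depend only on $X$, $f$ and $r$, and $C_r$ is taken large with respect to them and to $C_{r-1}$.

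\medskip\noindent
{\it Step 1: an invariant subvariety.} There is an irreducible $V\subsetneq\prod Y_{n_i}$ over $E$, containing $\xi$, with $\deg V\leq D^C$ and such that
\begin{equation}\label{sat}
\begin{array}{c}\text{every polynomial over $E$ of degree $\leq c\deg V$}\\ \text{which vanishes at $\xi$ vanishes on $V$.}\end{array}
\end{equation}
Here $c$ is a large constant. Indeed, cut $\prod Y_{n_i}$ by the given polynomial and take a component containing $\xi$. As long as (\ref{sat}) fails, cut again. This happens at most $kr$ times, and B\'ezout's theorem bounds the degree.

Recall that $V$ is defined by equations of degree $\leq\deg V$ whose differentials define its tangent space at the generic point. Apply (\ref{sat}) to the minors of their Jacobian matrix. We see that $V$ is smooth at $\xi$, and that the projection $\pi$ of $V$ to the first $r-1$ factors has its generic rank at $\xi$. By induction, $\pi(V)=\prod_{i<r}Y_{n_i}$. So the generic fibers of $\pi$ have some dimension $e'<\dim Y_0$, and the fiber through $\xi$ has dimension $e'$ at $\xi$.

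If $P$ is one of these equations, then $\tau(P)\circ\Phi$ vanishes at $\xi$, since $\Phi(\xi)=\tau(\xi)$. By (\ref{sat}), $\Phi(V)\subset\tau(V)$.

\medskip\noindent
{\it Step 2: a product inside $V$.} Write $\xi=(\xi',z)$ with $z=x_{n_r}$. The locus of $\xi$ over $E$ is contained in $V$, and it is \'etale over $Y_{n_r}$ at $\xi$. So the fiber $V_z$ of $V$ over $z$ is smooth at $\xi'$. Let $W$ be its component through $\xi'$. It is defined over $\Omega$. The map $\Phi$ is defined and \'etale at $\xi'$. Thus $\Phi(W)$ has the dimension of $W$, lies in $\tau(V_z)$ and contains $\tau(\xi')$. Hence $\Phi(W)=\tau(W)$.

Let $F'$ be the stable field generated by $F$ and the field of definition of $W$. Put $E':=\overline{F'}$ and let $Y'_j$ be the locus of $x_j$ over $E'$. If $\zeta$ is a generic point of $W$ over $\Omega$, then $(\zeta,z)$ is a generic point of $V$ over $E$, and $\zeta$, $z$ are independent over $E'$. So $W\times Y'_{n_r}\subset V$. By Lemma \ref{jet}, $E'\subset\overline{E(\zeta)}$. Therefore $Y'_{n_r}$ is also the locus of $z$ over $\overline{E(\zeta)}$, which is a component of a generic fiber of $\pi$. We obtain
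$$\dim Y'_j=e',\qquad\deg Y'_j\leq\deg V,\qquad E'\neq E.$$

Now $W$ is defined over $E'$, contains $\xi'$ and has degree $\leq\deg V$. The induction hypothesis for $F'$ shows that $W$ contains $Y^*:=\prod_{i<r}Y'_{n_i}$. Hence $Y^*\times Y'_{n_r}\subset V$. By Step 1, $V\cap(Y^*\times X)$ has dimension at most $\dim Y^*+e'$ at $\xi$. So
\begin{equation}\label{comp}
Y^*\times Y'_{n_r}\ \text{ is an irreducible component of }\ V\cap(Y^*\times X).
\end{equation}

\medskip\noindent
{\it Step 3: growth of heights.} Let $y$ be the Chow point of $Y_0'$. The field $F(y)$ is stable since $\tau(Y_0')=f(Y_0')$. It is not contained in $E$ since $e'<\dim Y_0$. Take a geometric height for $E(y)/E$ and put $u_j:=\hbar(Y'_j)=\hbar(\tau^jy)$.

By (\ref{comp}), we obtain $Y^*\times Y'_{n_r}$ from $Y^*\times X$ by at most $kr$ proper intersections with equations of $V$, taking a component each time. These equations have coefficients in $E$ and degree $\leq D^C$. The same is true after applying $\tau^j$. Therefore
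$$u_{n_r+j}\leq D^C\sum_{i<r}u_{n_i+j}\qquad\text{for all }j.$$
With $n:=n_r-n_{r-1}$, this implies $\limsup u_j^{1/j}\leq(rD^C)^{1/n}$. Lemma \ref{quot} now gives $(d_p/d_{p-1})^n\leq rD^C$. This is impossible if $n\geq C_r\log D$ with $C_r$ large.
\end{proof}

\section{Convergence toward the equilibrium measure}

For $\n=(n_1,\dots,n_s)\in\Z^s$ and $N$ large, let $\lambda_N[\n]$ be the law of $(x_{n_1},\dots,x_{n_s})$ under $\nu_N$. Let $\beta$ be the sum of the Fubini-Study forms of the factors of $(\P^a)^s$. For probability measures on this space, define
$$\dist(\lambda,\lambda'):=\sup\big\{\langle\lambda-\lambda',\phi\rangle:\ \phi\in{\cal C}^2,\ |\phi|\leq1,\ -\beta\leq\ddc\phi\leq\beta\big\}.$$
This distance defines the weak topology. It is convex, and it is subadditive for products of measures.

\begin{proposition}\label{conv}
Almost surely, $\lambda_N[\n]$ converges for every $\n$ to a measure $\lambda[\n]$, and $\lambda[\n+c]=\lambda[\n]$ for $c\in\Z$. Moreover, for $s\geq1$ and $0<\eta\leq1/2$, there are $C>0$ and $\theta<1$ with the following property. Let $c_1<\dots<c_r$ be integers with $c_{j+1}-c_j\geq CN$. Let $\n=(\n^1,\dots,\n^r)$ be an $s$-tuple, divided into $r$ non-empty blocks, such that the entries of $\n^j$ are within $(1-\eta)N$ of $c_j$. Then
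\begin{equation}\label{indep}
\E\,\dist\Big(\lambda[\n],\ \bigotimes_{j=1}^r\lambda_N[\n^j-c_j]\Big)\leq C\theta^N.
\end{equation}
\end{proposition}

The proof is an effective form of the variational principle of Szpiro-Ullmo-Zhang and Yuan \cite{SUZ,Yuan}, which was applied to regular automorphisms by Lee \cite{Lee}. We write it with determinants and Bergman functions, as in the study of Fekete points \cite{BBW}. The effectivity comes from the next lemma, whose constant does not depend on the variety.

\begin{lemma}\label{mean}
Let $V\subset\P^b$ be a subvariety of pure dimension $\kappa$. Let $\rho\geq0$ be a continuous function on a complex submanifold containing $V$, such that $\frac12\log\rho$ is $\ell\omega$-p.s.h. Then
$$\max_V\rho\leq\binom{\ell+\kappa}{\kappa}\int_V\rho\,\omega^\kappa.$$
\end{lemma}
\begin{proof}
Use unitary affine coordinates $w$ centered at a point of $V$. The function $u:=\rho\,(1+|w|^2)^\ell$ is p.s.h. and non-negative. Put $v:=\log|w|$, and let $m_t$ be the measure $\dc v\wedge(\ddc v)^{\kappa-1}$ on $V\cap\{v=t\}$. The Lelong number of $V$ at 0 is at least 1. So the Lelong-Jensen formula \cite[Ch. III]{Demailly} gives
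$$\langle m_t,u\rangle\geq\int_{V\cap\{v<t\}}u\,(\ddc v)^\kappa\geq u(0).$$
We have $\omega=\ddc\chi(v)$ with $\chi(t)=\frac12\log(1+e^{2t})$. Hence
$$\omega^\kappa\geq\kappa\,\chi'(v)^{\kappa-1}\chi''(v)\,\d v\wedge\dc v\wedge(\ddc v)^{\kappa-1}.$$
Since $(1+|w|^2)^{-1}=1-\chi'(v)$, the change of variable $\xi=\chi'(t)$ yields
$$\int_V\rho\,\omega^\kappa\geq u(0)\int_0^1(1-\xi)^\ell\kappa\xi^{\kappa-1}\d\xi=\rho(0)\binom{\ell+\kappa}{\kappa}^{-1}.$$
\end{proof}

Consider the product $\Gamma_N^r$, of dimension $\kappa:=kr$. Each of its points has $2r$ {\it end points} in $X$, namely the $x_{\pm N}$ of each factor. It also has $s$ {\it marked points}, namely the $x_i$ of the $j$-th factor for $i$ in $\n^j-c_j$. Let $S_\ell$ be the space of sections on $\Gamma_N^r$ given by polynomials of degree $\ell$ in each end point. Put $M:=\dim S_\ell$. We say that $M$ points of $\Gamma_N^r$ are {\it independent} if no non-zero element of $S_\ell$ vanishes at all of them.

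\begin{lemma}\label{equi}
For $N$ large, there is $\ell\leq e^{CN}$ with the following property. Let $y_1,\dots,y_M\in\Gamma_N^r(\Kb)$ be independent points whose end points have height $\leq h_0$. Let $\epsilon$ be the uniform probability measure on their $M$ tuples of marked points. Then
$$\E\,\dist\Big(\epsilon,\ \bigotimes_j\lambda_N[\n^j-c_j]\Big)\leq C\theta^N.$$
\end{lemma}
\begin{proof}
Let $\gamma$ be the sum of the pull-backs of $\omega$ by the end points. We view $\beta$ and the test functions $\phi$ on $\Gamma_N^r$ through the marked points. Take $\delta$ as in Lemma \ref{big}, and so close to 1 that $\deg_q(f^{2N})\leq\delta^{-N}\deg_p(f^{2N})$ for $q\neq p$ and $N$ large. Set
$$t:=\lfloor\delta^{N/2}\rfloor,\qquad\Delta:=\int\gamma^\kappa,\qquad\Delta':=\int(\gamma+t\beta)^\kappa,\qquad\ell:=t\Delta\leq e^{CN}.$$
By Lemma \ref{big}, the class of $s\gamma-\delta^N\beta$ is pseudo-effective. So
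$$0\leq\Delta'-\Delta\leq\kappa t\int\beta\wedge(\gamma+t\beta)^{\kappa-1}\leq\kappa s\,t\,\delta^{-N}\Delta'\leq C\Delta'/t.$$
It follows that the probability measure $\nu:=(\gamma+t\beta)^\kappa/\Delta'$ differs from $\gamma^\kappa/\Delta$, and hence from $\nu_N^{\otimes r}$, by a measure of mass $O(1/t)$.

The end points map $\Gamma_N^r$ birationally onto a variety of degree $\Delta$ in the Segre embedding. A general linear projection maps this variety birationally onto a hypersurface of degree $\Delta$ in $\P^{\kappa+1}$. The Hilbert function of this hypersurface gives
\begin{equation}\label{hilb}
M\geq\Delta\binom{\ell-\Delta+\kappa}{\kappa}\geq\Big(1-\frac Ct\Big)\Delta'\binom{\ell+\kappa}{\kappa}.
\end{equation}

Choose a basis $P_1,\dots,P_M$ of $S_\ell$ made of monomials, and write $|\cdot|$ for the Fubini-Study norm. So $|P_i|\leq1$. Fix $\sigma$ and a function $\phi$ as in the definition of $\dist$. For $0\leq u\leq t$, consider the Hermitian form $\int|P|^2e^{2\ell u\phi}\d\nu$ on $S_\ell$. Let $G_u$ be the Gram matrix of the $P_i$. Let $B_u:=\sum|P_i'|^2e^{2\ell u\phi}$, where $(P_i')$ is an orthonormal basis. Then $\int B_u\,\d\nu=M$, and $B_u$ is the supremum of $\rho:=|P|^2e^{2\ell u\phi}$ over the sections $P$ of norm 1.

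The form $\gamma+t\beta$ is the Fubini-Study form of a Segre-Veronese embedding of $(\P^a)^{2r}\times(\P^a)^s$. The function $\frac12\log\rho$ is $\ell(\gamma+t\beta)$-p.s.h. on this manifold. We apply Lemma \ref{mean} to the image of $\Gamma_N^r$ and use (\ref{hilb}). We get
$$B_u\leq\Delta'\binom{\ell+\kappa}{\kappa}\leq(1+C/t)M.$$
So $M^{-1}B_u\nu-\nu$ has mass $O(1/t)$, and
$$\frac{\d}{\d u}\log\det G_u=2\ell\int\phi B_u\,\d\nu=2\ell M\big(\langle\nu,\phi\rangle+O(1/t)\big).$$
Since $\det G_0\leq1$, we obtain $\frac12\log\det G_t\leq\ell M(t\langle\nu,\phi\rangle+C)$. Hadamard's inequality gives
$$|\det(P_i(y_j))|\,e^{\ell tM\langle\epsilon,\phi\rangle}\leq(\det G_t)^{1/2}\prod_jB_t(y_j)^{1/2}.$$
Note that $\log M\leq C\ell$. Taking the supremum over $\phi$, we find, for every $\sigma$,
$$\frac1{\ell M}\log|\det(P_i(y_j))|\leq C-t\,\dist\Big(\epsilon,\ \bigotimes_j\lambda_N[\n^j-c_j]\Big),$$
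where $C$ does not depend on $\sigma$. The determinant is a polynomial with integer coefficients in the end points, and it is not zero. By (H2), the expectation of the left-hand side is at least $-2rh_0$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{conv}]
We can assume that $N$ is large. Take $N'$ so large that the intervals $[c_j-N,c_j+N]$ lie in $[-N'/2,N'/2]$. Restricting an orbit to these intervals defines a rational map $\Gamma_{N'}\dashrightarrow\Gamma_N^r$.

A non-zero element of $S_\ell$ can be written as a polynomial of degree $\leq e^{CN}$ in the $r$ initial points of the orbits, because $f^{2N}$ is given by polynomials of degree $\leq e^{CN}$. This polynomial does not vanish on $X^r$. By Proposition \ref{dense} and the hypothesis on the gaps $c_{j+1}-c_j$, its pull-back to $\Gamma_{N'}$ is not zero. So $M$ general points of $\Gamma_{N'}$ have independent images in $\Gamma_N^r$.

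Lemma \ref{equi} also applies to the single factor $\Gamma_{N'}$, with the marked times $\n$. Let $M'$ be the corresponding number of points. By Proposition \ref{small}, the orbits in $\Gamma_{N'}$ all of whose points have height $\leq h_0$ are Zariski dense. So there is an $M\times M'$ array of such orbits in which each column has independent images in $\Gamma_N^r$ and each row is independent in $\Gamma_{N'}$.

The uniform measure on the marked tuples of the array is the mean of the measures of the columns. It is also the mean of the measures of the rows. Lemma \ref{equi} applied to the columns and to the rows gives
\begin{equation}\label{finite}
\E\,\dist\Big(\lambda_{N'}[\n],\ \bigotimes_j\lambda_N[\n^j-c_j]\Big)\leq C\theta^N.
\end{equation}

Take $r=1$ and $c_1=0$. We get $\E\,\dist(\lambda_N[\n],\lambda_{N+1}[\n])\leq C\theta^N$ for $N$ large. So $\lambda_N[\n]$ converges almost surely. Letting $N'\to\infty$ in (\ref{finite}) gives (\ref{indep}). Finally, (\ref{indep}) with $r=1$ and $N\to\infty$ shows that $\lambda[\n]=\lambda[\n-c_1]$.
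\end{proof}

\begin{corollary}\label{measure}
Almost surely, $\mu:=\lambda[0]=\lim\mu_N$ is invariant, integrates every $\psi_Q$, and has no mass on proper analytic sets. If all $n_j\geq0$, then $\lambda[\n]$ is the image of $\mu$ by $(f^{n_1},\dots,f^{n_s})$.
\end{corollary}
\begin{proof}
The integrability follows from Corollary \ref{moment} and Fatou's lemma. As $K$ is countable, $\mu$-almost every point is generic over $K$. In particular, its orbit is well defined. The measure $\lambda[(0,\n)]$ is carried by the closure of the graph of $(f^{n_1},\dots,f^{n_s})$, and its first marginal is $\mu$. This gives the last assertion. It follows that $f_*\mu=\lambda[1]=\lambda[0]=\mu$.

Assume that $\mu(Z)>0$, where $Z\neq X$ is cut out by a complex polynomial of degree $D$. By Poincar\'e recurrence, some point $x$, generic over $K$, visits $Z$ infinitely often. Let $P_1,\dots,P_r$ be a basis over $K$ of the forms of degree $D$ restricted to $X$. The polynomial $\det(P_i(z_j))$ vanishes on $Z^r$ but not on $X^r$. So it vanishes at $(f^{n_1}(x),\dots,f^{n_r}(x))$ for times with arbitrarily large gaps. This contradicts Proposition \ref{dense}.
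\end{proof}

\section{Speed of mixing}

We now prove (\ref{mix}) for almost every $\sigma$. Let $0=n_1\leq\dots\leq n_s$. Suppose first that $G:=n_{i+1}-n_i$ is the largest gap. Write $\n=(\n',\n'')$, where $\n'$ consists of the first $i$ entries.

Let $C\geq1$ be a constant given by Proposition \ref{conv} for $\eta=1/2$ and all lengths $\leq s$. Put $N_j:=\lfloor(4sC)^{-j}G\rfloor$ for $1\leq j\leq s$. For $G$ large, the $s$ open intervals with end points $N_j/(2s)$ and $CN_j$ are disjoint. There are only $s-1$ gaps. So for one of these numbers $N=N_j$, every gap is either $\leq N/(2s)$ or $\geq CN$.

Cut $\n$ at all the gaps of the second kind, which include $G$. The blocks have diameter $\leq N/2$, and their first entries are at distance $\geq CN$ from each other. We can thus apply (\ref{indep}) to $\n$, to $\n'$ and to $\n''$, with the same blocks. Since $N$ is comparable to $G$, we obtain
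$$\E\,\dist\big(\lambda[\n],\lambda[\n']\otimes\lambda[\n'']\big)\leq C\theta^G.$$
For a given $G$ there are at most $(G+1)^s$ tuples. So the sum, over all tuples, of $\theta^{-G/2}$ times this distance has finite expectation. Hence, almost surely,
$$\dist\big(\lambda[\n],\lambda[\n']\otimes\lambda[\n'']\big)\leq c\,\theta^{G/2}$$
with $c$ independent of $\n$. We extend the $\varphi_j$ to $\P^a$ and test on $\varphi_1\otimes\dots\otimes\varphi_s$. By Corollary \ref{measure}, this is (\ref{mix}) for $\alpha=2$ and for a largest gap.

For an arbitrary gap, we use induction on $s$. Suppose for instance that a largest gap $G$ lies to the right of $n_{i+1}$. We split the first and the third integral in (\ref{mix}) at this gap. The error is exponentially small in $G\geq n_{i+1}-n_i$. The two terms now have a common bounded factor, and the induction hypothesis applies to what remains.

For $\alpha<2$, we approximate each $\varphi_j$, assumed of norm 1, up to $O(\varepsilon^{\min(\alpha,1)})$ by a uniformly bounded function of ${\cal C}^2$ norm $O(\varepsilon^{-2})$. It is enough to take for $\varepsilon$ a small power of $\theta^{n_{i+1}-n_i}$. This completes the proof of (\ref{mix}).

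\begin{proof}[Proof of Corollary \ref{clt}]
We use cumulants, as in \cite{BG}. The joint cumulant of $\varphi\circ f^{n_1},\dots,\varphi\circ f^{n_s}$ is a polynomial in the joint moments, and it vanishes when the variables form two independent groups. By (\ref{mix}), it is $O(\theta^G)$, where $G$ is the largest gap. So the cumulant of order $s\geq2$ of $n^{-1/2}\sum_{j<n}\varphi\circ f^j$ is $O(n^{1-s/2})$. It tends to 0 for $s\geq3$, and to the stated variance for $s=2$. The result follows by the method of moments.
\end{proof}

\section{Entropy}

It remains to compute the entropy. We follow the approach of De Th\'elin-Vigny \cite{DTV1}, based on Yomdin's theory, after discarding the orbits which come too close to the indeterminacy set.

\begin{proposition}\label{entropy}
Almost surely, the entropy of $\mu$ is $\log d_p$.
\end{proposition}

Fix $\psi=\psi_Q$, where $Q$ vanishes on the base locus of a system of polynomials defining $f$. There is $c>0$ such that $f$ is holomorphic on the ball $B(x,e^{-c\psi(x)})$, with derivative at most $e^{c\psi(x)}$. By induction, the same is true, with the same $c$, for $f^L$ and $\psi_L:=\sum_{i<L}\psi\circ f^i$.

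\begin{lemma}\label{ui}
Almost surely, for every $\varepsilon>0$ there is an integer $R$ such that the set ${\cal G}_N$ of orbits with $\sum_{|i|\leq N}(\psi(x_i)-R)^+\leq\varepsilon N$ satisfies $\nu_N({\cal G}_N)\geq1-\varepsilon$ for infinitely many $N$. Moreover, the mean of the $\lambda_N[i]$, $|i|\leq N$, converges to $\mu$.
\end{lemma}
\begin{proof}
By (\ref{indep}) and the Borel-Cantelli lemma, for each rational $\eta$, the distance $\dist(\lambda_N[i],\mu)$ is almost surely exponentially small in $N$, uniformly for $|i|\leq(1-\eta)N$. This gives the last assertion. Put
$$a(\eta):=\liminf_{N\to\infty}\frac1N\sum_{(1-\eta)N<|i|\leq N}\int\psi(x_i)\,\d\nu_N.$$
By Corollary \ref{moment}, $\E\,a(\eta)\leq C\eta$. So, almost surely, $a(\eta)$ decreases to 0 with $\eta$. Fix $\eta$ and $R$ such that $a(\eta)<\varepsilon^2/4$ and $\int(\psi-R)^+\d\mu<\varepsilon^2/8$.

The functions $(\min(\psi,\vartheta N)-R)^+$ and $\min(1,(\psi-\vartheta N+1)^+)$ have Lipschitz norm $O(e^{\vartheta N})$. So for $\vartheta>0$ small and $|i|\leq(1-\eta)N$, their integrals for $\lambda_N[i]$ and for $\mu$ are exponentially close. Since $\psi$ is $\mu$-integrable, $N\mu\{\psi>\vartheta N-1\}\to0$. The second function then shows that, with $\nu_N$-probability tending to 1, we have $\psi(x_i)\leq\vartheta N$ for all these $i$. We conclude with the first function and Markov's inequality.
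\end{proof}

\begin{proof}[Proof of Proposition \ref{entropy}]
The entropy of $\mu$ is at most the topological entropy, which is at most $\log d_p$ \cite{DS1,Guedj}. For the converse, fix $0<\varepsilon<1/2$ and take $R$, $N$ as in Lemma \ref{ui}. Put $n:=2N$ and identify an orbit with its initial point. We choose an integer $r\geq R/\varepsilon$, then a large integer $L$, then a small $\rho>0$, all independent of $N$.

Dilate the charts of a finite atlas of $X$ by $1/\rho$. A {\it piece} is a ${\cal C}^r$ map $[0,1]^{2p}\to X$ whose derivatives of order $1,\dots,r$ are bounded by 1 in a dilated chart. We use two facts from \cite{Yomdin,Gromov}. First, a general linear section $X\cap A$ of dimension $p$ is covered by a number of pieces which is bounded independently of $A$. Second, if $u:[0,1]^{2p}\to\R^{2k}$ satisfies $\|D^ru\|\leq T$ with $T\geq1$, then the preimage of a unit ball is covered by at most $C(r)T^{2p/r}$ reparametrizations of the cube which turn $u$ into a piece.

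Let $u$ be a piece and $b$ an integer. Consider the points of $u$ at which $\lceil\psi_L\rceil=b$ and which are sent by $f^L$ into a given dilated unit ball. We cover them by reparametrizations which turn $f^L\circ u$ into a piece.
\begin{itemize}
\item If $b\leq2LR$, then $C(r)e^{Cb/r}$ reparametrizations suffice. Indeed, for $\rho$ small, $f^L$ is holomorphic near the image of $u$, its first derivative is $O(e^{cb})$, and its higher derivatives in the dilated charts are at most 1. So the second fact applies.
\item If $b>2LR$, then $C(r)e^{Cb}$ reparametrizations suffice. We cut the cube into cubes of side $e^{-3cb}/C(r)$, keep those which contain one of the points, and use Cauchy's estimates.
\end{itemize}
The constants $C$ in the exponents depend only on $f$ and $\psi$.

Divide an orbit in ${\cal G}_N$ into blocks of length $L$, the last one possibly shorter, and record the integer $b$ for each block. The sum of these integers is at most $(R+2)n$. The sum of those larger than $2LR$ is at most $2\varepsilon n$. For $L$ and $n$ large, the number of possible sequences is at most $e^{\varepsilon n}$, and so is $C(r)^{1+n/L}$.

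Let ${\cal P}$ be a finite partition of $X$ into sets with $\mu$-null boundaries, each contained in a dilated unit ball. Let $U$ be a cell of ${\cal P}_n:=\bigvee_{i\leq n}f^{-i}{\cal P}$. Applying the above count to the successive blocks, we obtain
$$\int_{A\cap U\cap{\cal G}_N}(f^n)^*\omega^p\leq e^{C\varepsilon n}$$
for $n$ large. Averaging over $A$ gives $\nu_N(U\cap{\cal G}_N)\leq e^{C\varepsilon n}/\deg_p(f^n)$. So the entropy of ${\cal P}_n$ for $\nu_N$ is at least $n(\log d_p-C\varepsilon)$, for infinitely many $N$.

The time averages of $\nu_N$ converge to $\mu$, and $\mu$ gives no mass to the boundaries of the cells or to the indeterminacy sets of the iterates. The subadditivity argument in Misiurewicz's proof of the variational principle then shows that the entropy of $\mu$ is at least $\log d_p-C\varepsilon$. We let $\varepsilon\to0$. This ends the proofs of Theorems \ref{main} and \ref{family}.
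\end{proof}

\end{document}
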